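# Derivation of the quantum linear Boltzmann equation: a quantum Wong–Zakai theorem for strong scattering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a quantum test particle, possibly with internal levels, in an infinite ideal Bose, Fermi or Maxwell–Boltzmann gas in three dimensions, at density of order $\varepsilon$. We prove that its reduced state follows the quantum linear Boltzmann equation in trace norm, with a polynomial error in $\varepsilon$, up to time $T/\varepsilon$ for every $T$. The potential need not be small and may have bound states. We also approximate the joint state of particle and gas, in norm, by the solution of a quantum stochastic differential equation. For infinite mass we obtain Dümcke's low-density semigroup for all rescaled times.

## 1. Introduction

Gough's quantum Wong–Zakai theorem [G] derives a quantum stochastic evolution from a Hamiltonian with emission, absorption and scattering terms. He observed that his conversion formula $\mathbf G=\mathbf G_0+\mathbf G_0\mathbf V\mathbf G$ has the form of the Lippmann–Schwinger equation. The basic physical example of such scattering is a particle in a dilute gas, where collisions are rare but strong. The question is whether its Schrödinger dynamics becomes Markovian, with coefficients given by the exact scattering amplitude.

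**Previous results.**

- Gough [G] proves convergence of matrix elements for finitely many noise channels. His assumption $\|\mathsf{VE}\|<1$ makes the Born series converge. Dereziński and De Roeck [DD] prove strong convergence when there is no scattering term. Reese [Re] extends the weak coupling limit to more general driving processes.
- Dümcke [D] derives the low density limit for an immobile finite-level system on a short interval of rescaled time. Quantum stochastic equations for this setting were obtained by Accardi and Lu [AL] and by Pechen [P].
- For a moving particle with recoil, Hornberger [H] found the non-perturbative *quantum linear Boltzmann equation*, which describes friction and collisional decoherence together. Its derivations are heuristic; see [VH].
- The closest rigorous results for a moving particle concern other environments. Eng and Erdős [EE] treat static obstacles with a small potential, and Erdős [E] treats weak coupling to phonons. Both prove weak convergence of a phase-space distribution to a classical Boltzmann equation.

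**What is new.** We derive Hornberger's equation from the many-body dynamics. To my knowledge this is its first rigorous derivation. The result holds in trace norm, for all kinetic times and all three statistics, with no smallness assumption on the potential. The initial state needs only a finite second moment of momentum, so macroscopic superpositions are allowed.

**Method.** We apply Gough's Wick-ordering prescription before taking the limit, with the exact two-body $T$-matrix as vertex. This gives an explicit approximate solution. Its main error comes from three-body collisions and has norm $O(\varepsilon)$, which is too large to discard over time $1/\varepsilon$. However, such a collision leaves two holes close together in the gas. Their relative motion is free and dispersive, so these errors add incoherently. No three-body scattering theory is needed.

The truncation in the number of collisions is a variant of the time-division argument of Erdős and Yau [EY]. The two-hole estimate is an instance of Kato smoothing [K].

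## 2. Model and results

### 2.1 The microscopic dynamics

Set $\hbar$ and the mass of a gas particle equal to $1$. Write $\lambda=\sqrt\varepsilon$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\hat v(Q)=(2\pi)^{-3}\int e^{-iQ\cdot r}v(r)\,dr$.

The test particle has Hilbert space $\mathfrak h=L^2(\mathbb R^3;\mathbb C^d)$, position $X$, momentum $P$ and Hamiltonian
$$H_S=P^2/2M+h,\qquad h=\operatorname{diag}(e_1,\dots,e_d),\qquad 0<M\le\infty .$$
The reduced mass is $\mu=(1+1/M)^{-1}$. The particle interacts with a gas particle at $x$ through $v(x-X)$, where $v$ is a smooth, compactly supported, Hermitian matrix function.

The gas has occupation numbers $\varepsilon g(q)^2$, with $g$ a real Schwartz function. We use the standard representations of the infinite gas in which its state is a Fock vacuum $\Omega$.

*Bose or Fermi gas* (upper or lower sign). Let $b_{\rm p},b_{\rm h}$ be the particle and hole annihilation fields of the Araki–Woods or Araki–Wyss representation. The physical field is
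$$b(k)=c(k)b_{\rm p}(k)+\lambda g(k)b_{\rm h}^*(k),\qquad c=\sqrt{1\pm\varepsilon g^2}.$$
Put
$$H_R=\int\tfrac{k^2}2(b_{\rm p}^*b_{\rm p}-b_{\rm h}^*b_{\rm h})\,dk,\qquad V=\iint\hat v(k-k')e^{-i(k-k')\cdot X}b^*(k)b(k')\,dk\,dk' .$$
The operator $B^*(k,q)=b_{\rm p}^*(k)b_{\rm h}^*(q)$ creates a particle–hole pair.

*Maxwell–Boltzmann gas.* The purification of a Poisson gas of independent particles is a coherent state of pairs. Thus $B(k,q)$ is now a Bose field, $b(k,q)=B(k,q)+\lambda g(q)\delta(k-q)$, and
$$H_R=\iint\tfrac{k^2-q^2}2B^*B\,dk\,dq,\qquad V=\iiint\hat v(k-k')e^{-i(k-k')\cdot X}b^*(k,q)b(k',q)\,dk\,dk'dq .$$

In each case $V$ is defined by multiplying out and normal ordering, keeping the constant term. Let $\mathcal H_n$ be the space of states of the test particle and $n$ pairs. The generator $H=H_S+H_R+V$ is essentially self-adjoint in $\bigoplus_n\mathcal H_n$ (§3.2). The reduced state is
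$$\rho_\varepsilon(t)=\operatorname{tr}_{\rm gas}\,e^{-itH}\big(\rho\otimes|\Omega\rangle\langle\Omega|\big)e^{itH}.$$

### 2.2 The limiting equation

Let $\mathbb B$ be an open ball containing $\operatorname{supp}v$, and let $\mathcal G(E)=(-\nabla^2/2\mu+h-E-i0)^{-1}$. Our only further assumption is:

**(R)** For every $E\ge\min_\alpha e_\alpha$, the operator $1+v\mathcal G(E)$ is injective on $L^2(\mathbb B;\mathbb C^d)$.

This excludes threshold resonances and eigenvalues in the continuous spectrum of the two-body problem. For $d=1$, injectivity above threshold is automatic by Rellich's uniqueness theorem and unique continuation. Then (R) holds for every $v\ge0$. For any scalar $v$, it holds for $sv$ when $s\in\mathbb R$ avoids a discrete set.

For a relative velocity $u$, define the matrix function $v_u$ by its columns:
$$v_u\mathbf e_\beta=e^{-i\mu u\cdot r}\big(1+v\mathcal G(\mu u^2/2+e_\beta)\big)^{-1}v\,e^{i\mu u\cdot r}\mathbf e_\beta .$$
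Thus $\hat v_u$ is the half-on-shell $T$-matrix. A collision $(P,q,\beta)\to(P-Q,q+Q,\alpha)$ has relative velocity $u=q-P/M$. Its amplitude and energy defect are
$$a_{\alpha\beta}(P,q,Q)=g(q)\hat v_u(Q)_{\alpha\beta},\qquad \Delta_{\alpha\beta}=Q\cdot u+Q^2/2\mu+e_\alpha-e_\beta .$$

For $z\in Q^\perp$, let $a^\circ_{\alpha\beta}(P,z,Q)$ be the value of $a_{\alpha\beta}$ at the unique $q\in z+\mathbb RQ$ with $\Delta_{\alpha\beta}=0$. Define
$$\ell=\sqrt{2\pi/|Q|}\;a^\circ,\qquad L_{Q,z}=e^{-iQ\cdot X}\ell(P,z,Q),\qquad \Gamma(P)=\iint\ell^*\ell\,dz\,dQ,$$
$$\Sigma(P)=\int g(q)^2\,\hat v_{q-P/M}(0)\,dq,\qquad H_{\rm eff}=H_S+\varepsilon\big(\operatorname{Re}\Sigma-\tfrac i2\Gamma\big).$$
The quantum linear Boltzmann equation is the Lindblad equation with generator
$$\mathcal L_\varepsilon\rho=-iH_{\rm eff}\rho+i\rho H_{\rm eff}^*+\varepsilon\iint L_{Q,z}\,\rho\,L_{Q,z}^*\,dz\,dQ. \tag{1}$$
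For $d=1$, the scattering amplitude is $-4\pi^2\mu\,\hat v_u(Q)$ on shell and the density is $\varepsilon(2\pi)^{-3}\int g^2$. After $Q\to-Q$, (1) is exactly the equation of [VH, §2.1], including its energy shift.

The pair space $\mathfrak k=L^2(dk\,dq)$ is itself a white-noise space. Put $Q=k-q$ and $\omega=(k^2-q^2)/2$, and let $z$ be the component of $q$ perpendicular to $Q$. Then $dk\,dq=|Q|^{-1}d\omega\,dz\,dQ$, so
$$F(k,q)=\sqrt{|Q|/2\pi}\int e^{is\omega}\tilde F(s,z,Q)\,ds \tag{2}$$
identifies $\mathfrak k$ unitarily with $L^2(\mathbb R_s;L^2(dz\,dQ))$.

Let $\mathcal K_n=\mathfrak h\otimes\mathfrak k^{\otimes n}$, and define $I_n:\mathcal K_n\to\mathcal H_n$ by $I_n\Phi=\int\Phi\prod_lB^*(k_l,q_l)\,\Omega$. Using (2), define $U_n(t)\psi\in\mathcal K_n$ as
$$(-i\lambda)^n\,1_{0<s_1<\dots<s_n<t}\;e^{-i(t-s_n)H_{\rm eff}}L_{Q_n,z_n}e^{-i(s_n-s_{n-1})H_{\rm eff}}\cdots L_{Q_1,z_1}e^{-is_1H_{\rm eff}}\psi. \tag{3}$$
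These are the time-ordered kernels of $U_t(\psi\otimes\Omega)$ for the Hudson–Parthasarathy equation [HP]
$$dU_t=-i\big(\lambda\,dA_t^*(L)+\lambda\,dA_t(L)+H_{\rm eff}\,dt\big)U_t,\qquad U_0=1 .$$

### 2.3 Results

**Theorem.** Assume (R), fix $T>0$, and take any of the three statistics. There is a constant $C$ such that, for all small $\varepsilon$, all $0\le t\le T/\varepsilon$ and every density matrix $\rho$,
$$\big\|\rho_\varepsilon(t)-e^{t\mathcal L_\varepsilon}\rho\big\|_1\le C\varepsilon^{1/300}\big(\operatorname{tr}\rho\langle P\rangle^2\big)^{1/2}. \tag{4}$$
Moreover, if $N$ is the largest integer with $N!\le\varepsilon^{-1/100}$, then
$$\Big\|e^{itH_R}e^{-itH}(\psi\otimes\Omega)-\sum_{n\le N}I_nU_n(t)\psi\Big\|\le C\varepsilon^{1/300}\|\langle P\rangle\psi\|. \tag{5}$$
For the Maxwell–Boltzmann gas, the sum may be replaced by $U_t(\psi\otimes\Omega)$.

The exponent is not optimized. The constants are uniform for $g$ in bounded subsets of Schwartz space, so the Bose and Fermi Gibbs states of fugacity $\varepsilon$ are included.

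For a matrix $F$, let $F^\natural$ keep only the entries with $e_\alpha=e_\beta$.

**Corollary A (Dümcke's limit for all times).** Assume (R) and $M=\infty$. The internal state $\sigma_\varepsilon(t)$ of an immobile atom with initial state $\sigma$ satisfies
$$\big\|e^{ith}\sigma_\varepsilon(t)e^{-ith}-e^{\varepsilon t\mathcal D}\sigma\big\|_1\le C\varepsilon^{1/300},\qquad 0\le t\le T/\varepsilon,$$
where
$$\mathcal D\sigma=-i[\operatorname{Re}\Sigma^\natural,\sigma]+2\pi\sum_\nu\iint g(q)^2\delta(\omega+\nu)\big(T_\nu\sigma T_\nu^*-\tfrac12\{T_\nu^*T_\nu,\sigma\}\big)dk\,dq .$$
Here $T_\nu$ keeps the entries of $\hat v_q(k-q)$ with $e_\alpha-e_\beta=\nu$.

**Corollary B (the quantum Rayleigh gas).** Assume (R), $d=1$ and $M<\infty$. Let the initial states have uniformly bounded kinetic energy. Suppose that, at $s=0$ and for a probability measure $F_0$,
$$\operatorname{tr}\rho_\varepsilon(s/\varepsilon)\,e^{i(\varepsilon\xi\cdot X+y\cdot P)}\longrightarrow\int e^{i(\xi\cdot x+y\cdot p)}\,dF_s(x,p)\qquad\text{for all }\xi,y .$$
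Then the same holds for all $s>0$. Here $F_s$ solves the linear Boltzmann equation with velocity $p/M$ and jumps $p\to p-Q$ at rate $\big(\int|\ell(p,z,Q)|^2dz\big)dQ$.

## 3. Preliminaries

### 3.1 Two-body scattering

**Lemma 1.**

(a) The function $v_u$ is supported in $\operatorname{supp}v$. For every $m$,
$$\|v_u\|_{C^m}\le C_m,\qquad \|v_u-v_{u'}\|_{C^m}\le C_m|u-u'|^{1/2}.$$

(b) With the $Q'$ integral performed first,
$$(\hat v_u-\hat v)(Q)_{\alpha'\beta}=-i\sum_\alpha\int_0^\infty\!dS\int dQ'\,\hat v(Q-Q')_{\alpha'\alpha}\,e^{-iS\Delta_{\alpha\beta}(u,Q')}\,\hat v_u(Q')_{\alpha\beta}. \tag{6}$$

(c) The function $\Gamma$ is bounded, $\Sigma$ and all its derivatives are bounded, and $\Sigma^\natural=(\operatorname{Re}\Sigma-\frac i2\Gamma)^\natural$.

*Proof.* (a) In channel $\alpha$, $\mathcal G(E)$ is convolution with $\mu e^{i\kappa_\alpha|y|}/(2\pi|y|)$. Here $\kappa_\alpha=\sqrt{2\mu(E-e_\alpha)}$ lies on the nonnegative real or imaginary axis. Hence $v\mathcal G(E)$ is compact and norm continuous on $L^2(\mathbb B)$. Its norm tends to zero as $E\to\infty$, by the high-energy resolvent estimate [A]. By (R), the inverses of $1+v\mathcal G(E)$ are uniformly bounded.

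The column $f_u=v_u\mathbf e_\beta$ solves $(1+v\mathcal G_u)f_u=v\mathbf e_\beta$, where $\mathcal G_u$ has the above kernel times $e^{-i\mu u\cdot y}$. It is smooth by elliptic regularity. Since $\mathcal G_u$ commutes with derivatives, differentiating the equation bounds $(1+v\mathcal G_u)^{-1}$ inductively in every Sobolev norm, uniformly in $u$, on functions supported in $\operatorname{supp}v$.

For $|u-u'|\le1$, the kernels of $\mathcal G_u$ and $\mathcal G_{u'}$ differ pointwise by at most $C|u-u'|^{1/2}$. The resolvent identity finishes (a).

(b) Fourier transform the equation for $f_u$ and use $(\Delta-i0)^{-1}=i\int_0^\infty e^{-iS\Delta}dS$. After the $Q'$ integration, the integrand is $O(\langle S\rangle^{-3/2})$ by free dispersion.

(c) The bounds follow from (a) and the formula $\Sigma(P)=\int g(u+P/M)^2\hat v_u(0)\,du$.

Now let $e_\beta=e_{\beta'}$. Put $f_\beta=e^{i\mu u\cdot r}v_u\mathbf e_\beta$ and $\varphi_\beta=e^{i\mu u\cdot r}\mathbf e_\beta-\mathcal Gf_\beta$, so that $f_\beta=v\varphi_\beta$. Then
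$$(2\pi)^3\hat v_u(0)_{\beta'\beta}=\langle\varphi_{\beta'},v\varphi_\beta\rangle+\langle\mathcal Gf_{\beta'},f_\beta\rangle .$$
The first matrix is Hermitian. The second gives the optical theorem
$$(\operatorname{Im}\hat v_u(0))_{\beta'\beta}=-\pi\sum_\alpha\int\delta(\Delta_{\alpha\beta})\,\overline{\hat v_u(Q)_{\alpha\beta'}}\,\hat v_u(Q)_{\alpha\beta}\,dQ .$$
Integrating against $g(q)^2dq$ gives $\operatorname{Im}\Sigma^\natural=-\Gamma^\natural/2$. ∎

In particular, $|a|\le C_m\langle q\rangle^{-m}\langle Q\rangle^{-m}$ for every $m$, uniformly in $P$. Moving $(P,q,Q)$ a distance $\delta\le1$ changes $a$ by at most $\delta^{1/2}$ times such a bound.

We need two more elementary facts. First, for $f\ge0$ and uniformly in $x_0$,
$$\int_{\mathbb R^3}\langle x-x_0\rangle^{-4}f(|x|^2)\,dx\le C\int_0^\infty f. \tag{7}$$
Indeed, the weight has integral at most $C\min(1,r^2)$ over any sphere of radius $r$.

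Second, for a bounded matrix function $F(P)$, let $Y_F$ have entries $-F_{\alpha\beta}/(e_\alpha-e_\beta)$ when $e_\alpha\ne e_\beta$, and zero otherwise. Then $[h,Y_F]=F^\natural-F$. So $1+\varepsilon Y_F$ intertwines $H_S+\varepsilon F$ with $H_S+\varepsilon F^\natural$ up to $O(\varepsilon^2)$. By Duhamel's formula,
$$\big\|e^{-it(H_S+\varepsilon F)}-e^{-it(H_S+\varepsilon F^\natural)}\big\|\le C\varepsilon,\qquad0\le t\le T/\varepsilon. \tag{8}$$

### 3.2 The generator acting on ordered pairs

On $\mathcal K_n$ we use as variables the pair momenta and the conserved total momentum $P_0$. Put $Q_l=k_l-q_l$ and $P_l=P_0-Q_1-\dots-Q_l$, so the test particle has momentum $P_n$. Fix a real $\chi\in C_c^\infty$ equal to $1$ on $\mathbb B$. At fixed $P_0$, define the following bounded operators.

- $W_j$ is convolution with $\hat v$ in $k_j$. It represents $v(x_j-X)$.
- $G,\mathcal T:\mathcal K_{n-1}\to\mathcal K_n$ multiply by $g(q_n)\hat v(Q_n)$ and by $a(P_{n-1},q_n,Q_n)$, respectively.
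- $\Xi_{ij}:\mathcal K_n\to\mathcal K_{n-1}$ integrates $(k_i,q_j)$ against $\hat\chi(q_j-k_i)g(q_j)$. The remaining particles and holes keep their order.

Put $E_{00}=\hat v(0)\int g^2$. Since $\chi v_u=v_u$ and $\chi v=v$,
$$\Xi_{nn}\mathcal T=\Sigma,\qquad \Xi_{nn}G=E_{00}. \tag{9}$$

Multiplying out $V$ gives
$$H=H_0+\lambda(V_++V_-)+\varepsilon E_{00}+H_{\rm st}.$$
With $K_n=H_S+\sum_l\omega_l$, the first three operators act by
$$H_0I_n=I_n\Big(K_n+\sum_jW_j\Big),\qquad V_+I_n=I_{n+1}G,\qquad V_-I_n=\sum_{i,j}\pm I_{n-1}\Xi_{ij}W_i. \tag{10}$$
The sign is $+$ when $i=j$. For the Maxwell–Boltzmann gas, only $i=j$ occurs and $H_{\rm st}=0$. In that case $H$ has exactly the scattering, emission, absorption and neutral terms of [G].

For the Bose and Fermi gases, $H_{\rm st}$ has two parts.

- The first consists of pair creation and annihilation terms with the extra factor $\lambda(c(k)-1)$. Its norm on $\mathcal H_n$ is at most $C\varepsilon^{3/2}(n+1)$.
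- The second consists of one-body operators on particles and on holes. At fixed $P_0$, their kernels are $(c(k)c(k')-1)\hat v(k-k')$ and $\pm\varepsilon g(k)g(k')\hat v(k'-k)$. Both are bounded by $C\varepsilon\langle k\rangle^{-2}\langle k'\rangle^{-2}$.

The usual bounds on creation operators give
$$\|I_n\|\le n!,\qquad \|(H-H_0)|_{\mathcal H_n}\|\le C\lambda(n+1). \tag{11}$$

Take as domain of $H$ the finite sums of vectors in $\mathcal H_n\cap D(H_S+H_R)$. Then $H$ is block tridiagonal with self-adjoint diagonal blocks. If $H^*f=\pm if$, taking imaginary parts gives
$$\sum_{m\le n}\|f_m\|^2\le C(n+1)\|f_n\|\|f_{n+1}\|.$$
Dividing by $n+1$ and summing forces $f=0$. So $H$ is essentially self-adjoint.

## 4. The approximate solution

Set
$$\gamma=\tfrac1{100},\qquad N'=N+2000,\qquad \eta=\varepsilon^{1-1/1000}.$$
We write $x\lessapprox y$ if $x\le C_\delta\,\varepsilon^{-\delta}y$ for every $\delta>0$, uniformly in $n\le N'+1$, $t\le T/\varepsilon$ and $\psi$. Since $N=o(\log(1/\varepsilon))$, we have $C^n\lessapprox1$ and $\|I_n\|\lessapprox\varepsilon^{-\gamma}$.

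By density we may assume that $\|\psi\|=1$ and that $\psi$ has compact momentum support. For $0\le n\le N'$, solve
$$i\partial_t\Phi_n=\big(K_n+\varepsilon\Sigma^\natural-i\eta1_{n>N}\big)\Phi_n+\lambda\mathcal T\Phi_{n-1},\qquad\Phi_n(0)=\delta_{n0}\psi, \tag{12}$$
with $\Phi_{-1}=0$. Put $\Psi=\sum_{n\le N'}I_n\Phi_n$. The damping $\eta$ makes the last sector negligible. By the rapid decay of $a$, the vector $\Psi$ is $C^1$ in $t$ and lies in the domain of $H$.

We write the solution in terms of the ages $S_1,\dots,S_n$ of the collisions. A *profile* $\theta$ is a function of $S\in\mathbb R^n$, of $P_0,Q_1,\dots,Q_n$, and of level indices $\alpha_0,\beta_1,\alpha_1,\dots,\alpha_n,\beta_{n+1}$. Abbreviate $a_l=a_{\alpha_l\beta_l}(P_{l-1},q_l,Q_l)$, and let $\Delta_l$ be the corresponding energy defect. Define
$$\Phi[\theta]_{\beta_{n+1}}=(-i\lambda)^n\sum\Big(\prod_{l=1}^na_l\Big)\Big(\int e^{-i\sum_lS_l\Delta_l}\,\theta\,dS\Big)(e^{-itH_S}\psi)_{\alpha_0}(P_0), \tag{13}$$
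summing over the other level indices. There are at most $d^{2n+2}\lessapprox1$ terms, so we estimate one term at a time.

Iterating (12) gives $\Phi_n=\Phi[\theta_n]$, where
$$\theta_n=1_{t>S_1>\dots>S_n>0}\;e^{-\eta S_{N+1}}\prod_{l=0}^n\Big[e^{-i\varepsilon(S_l-S_{l+1})\Sigma^\natural(P_l)}\Big]_{\beta_{l+1}\alpha_l}.$$
Here $S_0=t$, and $S_l=0$ for $l>n$. By Lemma 1(c), $|\theta_n|\le1$. Its $Q$-derivatives of order at most two, and its total variation in any one $S_l$, are $\lessapprox1$.

**Lemma 2.** If $|\theta|\le\Theta(S)$, then $\|\Phi[\theta]\|^2\lessapprox\varepsilon^n\int\Theta^2\,dS$.

*Proof.* Fix $P_0$. We have $dq_l\,dQ_l=|Q_l|^{-1}d\Delta_l\,dz_l\,dQ_l$. Bound $|a_l|$ by $C\langle z_l\rangle^{-2}\langle Q_l\rangle^{-2}$, and apply Plancherel's theorem in $\Delta_1,\dots,\Delta_n$. The remaining integrals are against the finite measure
$$d\mathfrak m=\langle z\rangle^{-4}\langle Q\rangle^{-4}|Q|^{-1}dz\,dQ. \qquad ∎$$

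The proof uses only that bound on $a_l$. It therefore also applies with $a_l^\circ$ or $\langle Q_l\rangle a_l$ in place of $a_l$, and with a derivative of $g$ in place of $g$. Applied to $\theta_n$, it gives
$$\|\Phi_n\|^2\lessapprox1/n!,\qquad\|\Phi_{N'}\|^2\lessapprox(\varepsilon/\eta)^{2000}=\varepsilon^2. \tag{14}$$

The next lemma says that a scattered particle disperses away from the test particle, whatever collisions occur afterwards.

**Lemma 3.** Let $|\partial^m_{Q_j}\theta|\le\Theta(S)$ for $|m|\le2$, with $\Theta$ bounded and compactly supported. Then
$$\|W_j\Phi[\theta]\|^2\lessapprox\varepsilon^n\int\langle S_j\rangle^{-3}\,\Theta^2\,dS .$$

*Proof.* Lemma 2 handles $|S_j|\le1$, so assume that $\theta$ vanishes there. Fix $P_0$ and omit the last factor of (13).

Change variables from $q_l$ to $u_l=q_l-P_{l-1}/M$. The Jacobian is $1$. Write $(S,u,Q)$ for $(S_j,u_j,Q_j)$, and $\xi$ for the variables of the other pairs. A term of (13) takes the form
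$$\phi=-i\lambda\,g(u+P_{j-1}/M)\,\hat v_u(Q)\int e^{-iS(Q\cdot u+Q^2/2\mu)}F(S,Q,\xi)\,dS .$$
The function $F$ does not depend on $u$. It depends on $Q$ only through $\theta$ and the factors $g(u_l+P_{l-1}/M)$ with $l>j$. By the proof of Lemma 2,
$$\sup_{Q,\,|m|\le2}\|\partial_Q^mF(S,Q,\cdot)\|_2^2\lessapprox\varepsilon^{n-1}\int\Theta^2\prod_{l\ne j}dS_l. \tag{15}$$

Shifting $k_j$ by $Q'$ shifts $Q$ by $Q'$ and each $u_l$ with $l>j$ by $Q'/M$. Take the unitary Fourier transform in these $u_l$, keeping the name $\xi$. This preserves (15). If $r$ is the variable dual to $Q$, then $W_j$ becomes multiplication by $v(r+r_0(\xi))$ for a linear function $r_0$. It therefore suffices to bound
$$\int d\xi\,\sup_r\int du\,\Big|\int e^{iQ\cdot r}\phi\,dQ\Big|^2. \tag{16}$$

Put $w_u=(1-\nabla^2)v_u$, which is uniformly bounded and supported in $\mathbb B$. Write
$$\langle Q\rangle^2\hat v_u(Q)=(2\pi)^{-3}\int e^{-iQ\cdot r'}w_u(r')\,dr',\qquad\langle Q\rangle^{-2}F=\int e^{iQ\cdot y}f(S,y,\xi)\,dy .$$
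With $x=r-r'+y$, the $Q$ integral is the free Schrödinger kernel
$$\int e^{iQ\cdot x-iS(Q\cdot u+Q^2/2\mu)}dQ=\Big(\frac{2\pi\mu}{iS}\Big)^{3/2}e^{i\mu x^2/2S}\,e^{-i\mu x\cdot u}\,e^{i\mu Su^2/2}.$$
For fixed $r'$ and $y$, the factor $w_u(r')e^{-i\mu x\cdot u}$ is bounded and independent of $S$. Apply Minkowski's inequality in $(r',y)$, then (7), then Plancherel's theorem between $S$ and $\mu u^2/2$. The $u$ integral in (16) is at most
$$C\varepsilon\Big[\int dy\Big(\int|S|^{-3}|f|^2dS\Big)^{1/2}\Big]^2\le C\varepsilon\iint\langle y\rangle^4|S|^{-3}|f|^2\,dS\,dy .$$
Finally, $\int\langle y\rangle^4|f|^2dy\le C\sum_{|m|\le2}\int\langle Q\rangle^{-4}|\partial^m_QF|^2dQ$. Integrate in $\xi$ and use (15). ∎

Let $\Phi_n^\circ$ be $\Phi_n$ with every $a_l$ in (13) replaced by $a_l^\circ$. The next lemma puts the collisions on shell and controls the effects of quantum statistics.

**Lemma 4.**

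(a) $\|\Phi_n-\Phi_n^\circ\|\lessapprox\varepsilon^{1/8}$.

(b) The functions $\int\langle k_j\rangle^{-2}|\Phi_n|\,dk_j$ and $\int\langle q_j\rangle^{-2}|\Phi_n|\,dq_j$ have $L^2$ norms $\lessapprox\varepsilon^{1/8}$. In these integrals, $P_0$ and all other $k_l,q_l$ are held fixed.

(c) For every operator $O$ on $\mathfrak h$ with $\|O\|\le1$,
$$|\langle I_n\Phi_n,OI_n\Phi_n\rangle-\langle\Phi_n,O\Phi_n\rangle|\lessapprox\varepsilon^{1/8-2\gamma}.$$

*Proof.* Put $\delta=\varepsilon^{3/4}$ and $\kappa=\varepsilon^{1/4}$. Bounded variation gives $|\int e^{-iS_l\Delta_l}\theta_n\,dS_l|\lessapprox|\Delta_l|^{-1}$. Use this in the proof of Lemma 2, applying Plancherel only in the other variables. Each term $\phi$ of $\Phi_n$ then satisfies
$$\|1_{|\Delta_l|>\delta}\,\phi\|\lessapprox(\varepsilon/\delta)^{1/2}=\varepsilon^{1/8}. \tag{17}$$
This remains true if some of the $a_i$ are replaced by $a_i^\circ$.

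(a) Replace the factors one at a time. On $|\Delta_l|\le\delta$,
$$|a_l-a_l^\circ|\le C(\delta/|Q_l|)^{1/2}\langle z_l\rangle^{-2}\langle Q_l\rangle^{-2}.$$
Since $\int|Q|^{-1}d\mathfrak m<\infty$, this region contributes $\lessapprox\delta^{1/2}$. Use (17) on its complement.

(b) By Cauchy–Schwarz and (17), we may restrict to $|\Delta_j|\le\delta$. As a function of $k_j$, $\Delta_j$ is $k_j^2/2\mu$ plus an affine function. So (7) gives $\int\langle k_j\rangle^{-4}1_{|\Delta_j|\le\delta}\,dk_j\le C\delta$, and Cauchy–Schwarz applies again.

As a function of $q_j$, $\Delta_j$ has quadratic part $(1/M-1)q_j^2/2$. The same argument works unless $M=1$. If $M=1$, then $\Delta_j$ is affine in $q_j$ with gradient $P_{j-1}-k_j$. Where this gradient has length at least $\kappa$, we get the bound $(\delta/\kappa)^{1/2}$. Elsewhere $z_j$ lies in a disc of radius $\kappa$, and the proof of Lemma 2 gives the bound $\kappa$.

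(c) We have $I_n^*I_n=\sum\pm J_{\sigma\pi}$, where $J_{\sigma\pi}$ permutes particles by $\sigma$ and holes by $\pi$. The identity has sign $+$, and there are at most $(n!)^2\lessapprox\varepsilon^{-2\gamma}$ terms. It suffices to show $|\langle\Phi_n,OJ_{\sigma\pi}\Phi_n\rangle|\lessapprox\varepsilon^{1/8}$ for each other term.

Suppose first that $\sigma=\pi\ne\mathrm{id}$. Neither $a_l^\circ$ nor $\Delta_l-\omega_l$ depends on any $\omega_i$. Under (2), therefore, $\Phi_n^\circ$ is supported in $s_1<\dots<s_n$, with $s_l=-S_l$. Hence $\langle\Phi_n^\circ,OJ_{\sigma\sigma}\Phi_n^\circ\rangle=0$, and (a) applies.

Now suppose that $\sigma\ne\pi$. Let $\Pi_{ij}$ average over the translations
$$(k_i,q_j)\mapsto(k_i+y,\;q_j+y),\qquad y\perp k_i-q_j,\quad|y|\le\kappa .$$
It is a self-adjoint contraction commuting with $O$. The operator $\Pi_{ll}$ moves only $z_l$, which enters (13) only through $a_l$. Thus $\|(1-\Pi_{ll})\Phi_n\|\lessapprox\kappa^{1/2}=\varepsilon^{1/8}$.

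If $i<j$, then on each plane of translations $\Delta_i$ equals $y^2/2\mu$ plus an affine function. The set $|\Delta_i|\le\delta$ has area at most $C\delta$ in that plane. Young's inequality and Cauchy–Schwarz give $\|\Pi_{ij}1_{|\Delta_i|\le\delta}\|\le C\delta^{1/2}/\kappa$. With (17), this yields $\|\Pi_{ij}\Phi_n\|\lessapprox\varepsilon^{1/8}$.

Label the permutations so that $\Pi_{ll}J_{\sigma\pi}=J_{\sigma\pi}\Pi_{\sigma(l)\pi(l)}$. Since $\sigma\ne\pi$, some $l$ has $\sigma(l)<\pi(l)$. Inserting $1=(1-\Pi_{ll})+\Pi_{ll}$ completes the proof. ∎

## 5. Recollisions

Define the remainders
$$r_{nj}=W_j\Phi_n\quad(j<n),\qquad r_{nn}=W_n\Phi_n-\lambda(\mathcal T-G)\Phi_{n-1}.$$

**Proposition 5.** For $1\le j\le n\le N'$,
$$\int_0^t\|r_{nj}(s)\|\,ds\lessapprox1,\qquad\Big\|\int_0^te^{isH}I_nr_{nj}(s)\,ds\Big\|\lessapprox\varepsilon^{1/64-\gamma}\|\langle P\rangle\psi\| .$$

*Proof.* **Step 1: the two-body cancellation.** Let
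$$\theta_n'=1_{S_n>0}\cdot\theta_n|_{S_n=0+}=1_{S_n>0}\,\delta_{\beta_{n+1}\alpha_n}\theta_{n-1}.$$
Define $W_n\Phi[\theta_n']$ by cutting off large $S_n$ and removing the cutoff. The limit exists in norm by Lemma 3. By (6), it equals $\lambda(\mathcal T-G)\Phi_{n-1}$. Hence $r_{nn}=W_n\Phi[\theta_n-\theta_n']$.

On $0<S_n<S_{n-1}$, the $S_n$-derivative of $\theta_n$ is $\lessapprox\eta$, as are its first two $Q$-derivatives. So, for $|m|\le2$,
$$|\partial_Q^m(\theta_n-\theta_n')|\lessapprox1_{t>S_1>\dots>S_{n-1}>0}\big(1_{S_n>S_{n-1}}+\eta S_n1_{0<S_n<S_{n-1}}\big). \tag{18}$$

**Step 2: isolating three-body collisions.** Put $R=\varepsilon^{-1/32}$. For $n\ge2$ and $j\in\{n-1,n\}$, let $r^{\rm near}$ be the part of $r_{nj}$ whose profile is restricted to $S_{n-1},S_n\le R$. In all other cases put $r^{\rm near}=0$. Let $r^{\rm far}=r_{nj}-r^{\rm near}$.

Lemma 3 gives the following bounds on squared norms. Each age not displayed contributes a factor $\varepsilon t\le T$.

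- If $j\le n-2$, two ages are smaller than $S_j$. The bound is $\varepsilon^3\int_0^t\langle S\rangle^{-3}S^2dS\lessapprox\varepsilon^3$.
- If $j=n-1$, or if $j=n\ge2$ and we take the first term of (18), the other of the last two ages is smaller than $S_j$. The bound is $\varepsilon^2\int\langle S\rangle^{-3}S\,dS$. This is $O(\varepsilon^2)$ for the near part. It is $O(\varepsilon^2/R)$ for the far part, where $S_j>R$.
- If $j=n=1$, the first term of (18) gives $\varepsilon\langle t\rangle^{-2}$.
- The second term of (18) gives $\varepsilon\eta^2\int_0^t\langle S\rangle^{-3}S^2dS\lessapprox\varepsilon\eta^2$.

Consequently
$$\|r^{\rm far}\|\lessapprox\varepsilon R^{-1/2}+\lambda\langle t\rangle^{-1},\qquad\|r^{\rm near}\|\lessapprox\varepsilon .$$
This proves the first claim, and the second claim for $r^{\rm far}$.

**Step 3: the last two holes are close together.** Let $p=(q_{n-1}-q_n)/2$ and $y=-i\nabla_p$. Then $e^{i\xi\cdot y}$ translates $(q_{n-1},q_n)$ by $(\xi,-\xi)$ at fixed $k_l$ and $P_0$. It commutes with every $W_j$. We claim that
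$$\|(e^{i\xi\cdot y}-1)r^{\rm near}\|\lessapprox\varepsilon R^3|\xi|^{1/2}\|\langle P\rangle\psi\|. \tag{19}$$

By Step 2, only $|\xi|\le1$ needs proof. Fix $S_{n-1},S_n\in[0,R]$ and the momenta of the last two pairs. In the first $n-2$ pairs, (13) has the form treated in Lemma 2, with profile
$$-\varepsilon\,\theta^{\rm near}\prod_{l=n-1}^na_le^{-iS_l\Delta_l}.$$
Here $\theta^{\rm near}$ and its first $Q$-derivatives are $\lessapprox1$. By Lemma 1, the translation changes this profile by
$$\lessapprox\varepsilon R\,|\xi|^{1/2}\langle P_{n-2}\rangle\prod_{l=n-1}^n\langle q_l\rangle^{-2}\langle Q_l\rangle^{-2}.$$
Use $\langle P_{n-2}\rangle\le C^n\langle P_0\rangle\prod_{l\le n-2}\langle Q_l\rangle$ and apply Lemma 2. Then integrate over the last two pairs, and use Minkowski's inequality in $S_{n-1},S_n$. This proves (19).

Put $\varrho=R^{-7}$ and $\zeta=e^{-\varrho^2y^2/2}$. This operator is the average of $e^{i\varrho\xi\cdot y}$ over a standard Gaussian $\xi$. Therefore
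$$\|(1-\zeta)r^{\rm near}\|\lessapprox\varepsilon R^{-1/2}\|\langle P\rangle\psi\|,$$
and this part also satisfies the second claim.

**Step 4: the holes disperse.** Let $H_n=K_n+\sum_jW_j$. The holes do not interact in $H_n$, so $H_n=-p^2\otimes1+1\otimes H'$ for a self-adjoint $H'$ in the remaining variables. In the $y$ representation, the kernel of $e^{-isp^2}$ is bounded by $C|s|^{-3/2}$. Hence
$$\|\zeta e^{isH_n}\zeta\|\le\min\big(1,\;C(\varrho^2|s|)^{-3/2}\big).$$
Let $J$ be an interval of length at most $\tau=R^{15}$. Expanding the square and applying Schur's test gives
$$\Big\|\int_Je^{isH_n}\zeta r^{\rm near}(s)\,ds\Big\|^2\le C\varrho^{-2}\int_J\|r^{\rm near}\|^2ds\lessapprox\varrho^{-2}\tau\varepsilon^2 .$$
If $s_0,s\in J$, then (10), (11) and Duhamel's formula give
$$\|e^{i(s-s_0)H}I_n-I_ne^{i(s-s_0)H_n}\|\lessapprox\varepsilon^{-\gamma}\lambda\tau .$$
Divide $[0,t]$ into $O(1/(\varepsilon\tau))$ such intervals. Since $\lambda=R^{-16}$,
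$$\Big\|\int_0^te^{isH}I_n\zeta r^{\rm near}ds\Big\|\lessapprox\varepsilon^{-\gamma}\big(\varrho^{-1}\tau^{-1/2}+\lambda\tau\big)\le2\varepsilon^{-\gamma}R^{-1/2}. \qquad ∎$$

## 6. Proof of the theorem

**The residual.** Combining (9), (10) and (12) gives the exact identity
$$(H-i\partial_t)\Psi=\varepsilon(\Sigma-\Sigma^\natural)\Psi+\mathcal E_1+\dots+\mathcal E_5, \tag{20}$$
where
$$\begin{aligned}
\mathcal E_1&=\sum_{n,j}I_nr_{nj},\\
\mathcal E_2&=\lambda\sum_{n,i,j}\pm I_{n-1}\Xi_{ij}r_{ni},\\
\mathcal E_3&=H_{\rm st}\Psi+\varepsilon\sum_n\sum_{j<n}\pm I_{n-1}\Xi_{nj}(\mathcal T-G)\Phi_{n-1},\\
\mathcal E_4&=i\eta\sum_{n>N}I_n\Phi_n,\\
\mathcal E_5&=\lambda I_{N'+1}G\Phi_{N'}+\varepsilon I_{N'}(E_{00}-\Sigma)\Phi_{N'} .
\end{aligned}$$
For the Maxwell–Boltzmann gas, $\mathcal E_3=0$. We bound $\|\int_0^te^{isH}\mathcal E_m\,ds\|$ in turn.

1. By Proposition 5, $\mathcal E_1$ contributes $\lessapprox\varepsilon^{1/64-\gamma}\|\langle P\rangle\psi\|$.

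2. By the same proposition, $\mathcal E_2$ contributes $\lessapprox\varepsilon^{1/2-\gamma}$.

3. For $j<n$, at fixed $P_0$,
$$|\Xi_{nj}(\mathcal T-G)\Phi_{n-1}|\le C|g(q_n)|\int\langle q_j\rangle^{-2}|\Phi_{n-1}|\,dq_j .$$
Lemma 4(b) controls this term and the one-body part of $H_{\rm st}$. The pair part of $H_{\rm st}$ is smaller. So $\mathcal E_3$ contributes $\lessapprox\varepsilon^{1/8-\gamma}$.

4. For $n>N$, (14) and Lemma 4(c) give
$$\|I_n\Phi_n\|^2\lessapprox\varepsilon^\gamma+\varepsilon^{1/8-2\gamma}\lessapprox\varepsilon^\gamma. \tag{21}$$
So $\mathcal E_4$ contributes $\lessapprox(\eta/\varepsilon)\varepsilon^{\gamma/2}=\varepsilon^{1/250}$.

5. By (14), $\mathcal E_5$ contributes $\lessapprox\varepsilon^{1/2-\gamma}$.

The first term of (20) vanishes if $d=1$. In general we remove it by replacing $\Psi$ with $(1+\varepsilon Y)\Psi$, where $Y=Y_\Sigma$. Indeed,
$$(H-i\partial_t)\,\varepsilon Y\Psi=\varepsilon(\Sigma^\natural-\Sigma)\Psi+\varepsilon[V,Y]\Psi+\varepsilon Y(H-i\partial_t)\Psi .$$
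Lemma 3 gives $\|W_j\Phi_n\|+\|W_jY\Phi_n\|\lessapprox\lambda$, since the smooth function $Y(P_n)$ can be included in the profile. With (11), this yields $\|[V,Y]\Psi\|\lessapprox\varepsilon^{1/2-\gamma}$. The first claim of Proposition 5 and items 2–5 give $\int_0^t\|(H-i\partial_s)\Psi\|\,ds\lessapprox\varepsilon^{-\gamma}$. Both new terms therefore contribute $\lessapprox\varepsilon^{1/2-\gamma}$.

Now integrate the derivative of $e^{isH}(1+\varepsilon Y)\Psi(s)$. Drop $\varepsilon Y\Psi$ at the endpoints, and drop the sectors $n>N$ using (21). Since $1/64-\gamma>1/250$,
$$\Big\|e^{-itH}(\psi\otimes\Omega)-\sum_{n\le N}I_n\Phi_n(t)\Big\|\lessapprox\varepsilon^{1/250}\|\langle P\rangle\psi\|. \tag{22}$$

**Identifying the limit.** Let $n\le N$, and substitute $s_l=t-S_l$ in (13). Under (2), the vector $e^{it\sum_l\omega_l}\Phi_n^\circ(t)$ is exactly (3) with $H_S+\varepsilon\Sigma^\natural$ in place of $H_{\rm eff}$. Lemma 1(c), (8) and Lemma 4(a) give
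$$\big\|e^{it\sum_l\omega_l}\Phi_n(t)-U_n(t)\psi\big\|\lessapprox\varepsilon^{1/8}. \tag{23}$$
Together with (22) and $\|I_n\|\lessapprox\varepsilon^{-\gamma}$, this proves (5).

The tail satisfies
$$\sum_{n>N}\|U_n(t)\psi\|^2\le\sum_{n>N}\frac{(T\|\Gamma\|)^n}{n!}\lessapprox\varepsilon^\gamma. \tag{24}$$
For the Maxwell–Boltzmann gas, $I_n$ is isometric on time-ordered kernels. The sum in (5) can then be completed to $U_t(\psi\otimes\Omega)$.

Finally, let $O$ act on $\mathfrak h$ with $\|O\|\le1$. It preserves the orthogonal sectors $\mathcal H_n$. By (22), Lemma 4(c), (23) and (24), its expectation in the true state differs from
$$\sum_{n\ge0}\langle U_n(t)\psi,\,O\,U_n(t)\psi\rangle$$
by $\lessapprox\varepsilon^{1/250}\|\langle P\rangle\psi\|$. This series is the Dyson expansion of $\operatorname{tr}\big(O\,e^{t\mathcal L_\varepsilon}|\psi\rangle\langle\psi|\big)$ in the bounded last term of (1). Taking the supremum over $O$ proves (4) for pure states. The spectral decomposition of $\rho$ and Cauchy–Schwarz give the general case. ∎

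## 7. Proofs of the corollaries

**Corollary A.** For $M=\infty$, the position $X$ is conserved. By translation invariance, the internal dynamics does not depend on its value. Apply (4) to the product of $\sigma$ with any fixed smooth wave packet, and trace out the position.

Since $\ell$ and $\Sigma$ no longer depend on $P$, (1) becomes a closed matrix equation $\dot\sigma=-i[h,\sigma]+\varepsilon\mathcal D_0\sigma$. Averaging $\mathcal D_0$ over the group generated by $-i[h,\cdot]$ keeps only products of jump operators with equal Bohr frequency, and so gives $\mathcal D$. The argument for (8), with $[h,\cdot]$ in place of $h$, replaces $\mathcal D_0$ by $\mathcal D$ at cost $O(\varepsilon)$. ∎

**Corollary B.** By (4), we may use the Lindblad evolution. For a bounded continuous function $J$, put
$$O_J=e^{i\varepsilon\xi\cdot X/2}J(P)\,e^{i\varepsilon\xi\cdot X/2}.$$
Then $\|O_J\|=\|J\|_\infty$, and $J(p)=e^{iy\cdot p}$ gives the observable in the statement. The dual of (1) preserves this form. With $s=\varepsilon t$ and $p_\pm=p\pm\varepsilon\xi/2$, it reads
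$$\partial_sJ=\frac{i\xi\cdot p}MJ+i\big(\overline{\Sigma(p_+)}-\Sigma(p_-)\big)J+\iint\overline{\ell(p_+,z,Q)}\,\ell(p_-,z,Q)\,J(p-Q)\,dz\,dQ .$$
By Lemma 1, the last two terms converge, in operator norm on bounded continuous functions, to
$$\iint|\ell(p,z,Q)|^2\big(J(p-Q)-J(p)\big)\,dz\,dQ.$$
Hence the solutions converge uniformly to a function $J_s$, and $e^{i\xi\cdot x}J_s(p)$ solves the backward Boltzmann equation.

The initial momentum distributions are tight. The function $J_s$ is a bounded, locally uniform limit of trigonometric polynomials. The hypothesis at time zero therefore gives
$$\operatorname{tr}\rho_\varepsilon(0)O_{J_s}\longrightarrow\int e^{i\xi\cdot x}J_s(p)\,dF_0=\int e^{i(\xi\cdot x+y\cdot p)}\,dF_s. \qquad ∎$$
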